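# CLS-Complete Approximate Nash Equilibria in Lipschitz Coordination Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goldberg and Katzman showed that pure approximate equilibria of Lipschitz polymatrix games are PPAD-complete to compute. We show that equilibria remain hard to approximate when every pairwise interaction is one of common interest. There is a constant $\epsilon>0$ such that, with each player's payoffs scaled into $[0,1]$, finding a possibly mixed $\epsilon$-approximate Nash equilibrium of a two-action network coordination game is CLS-complete. So is finding a pure one in an $N$-player game with Lipschitz value $N^{-\alpha}$, for any $\alpha\in(2/3,1)$. Earlier hardness results for mixed equilibria of potential games needed exponentially small error. It follows that mixed equilibria of linear congestion games have no polynomial-time approximation scheme unless CLS is solvable in polynomial time. The proof uses the recent PCP theorem for PPAD. Its main new step is a small perturbation of the potential that turns unwanted saddle points into solutions of a PPAD-hard problem.

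## 1 Introduction

In a polymatrix game, each player picks one action and uses it in a separate two-player game with each of the others. We scale each player's total payoff into $[0,1]$, and call a profile an $\epsilon$-approximate equilibrium if nobody can gain more than $\epsilon$ by deviating. Rubinstein [Rub18] proved that finding one is PPAD-complete for some constant $\epsilon$.

A game is *$\lambda$-Lipschitz* if no player can move another player's payoff by more than $\lambda$. For small $\lambda$ such games have pure approximate equilibria [AS13]. Goldberg and Katzman [GK22] showed that these too are PPAD-complete to find. Small influence alone therefore does not make equilibria accessible.

The other classical reason to expect pure equilibria is a potential function. In a *coordination game* both ends of an edge receive the same payoff, so every sequence of improving moves terminates. Here we grant both properties at once, together with a constant error, and determine the complexity of what remains. The problem is complete for $\mathrm{CLS}=\mathrm{PPAD}\cap\mathrm{PLS}$. It is thus as hard as finding an exact mixed equilibrium of an arbitrary coordination game.

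### 1.1 Background, Related Work

**Lipschitz Games.** Azrieli and Shmaya [AS13] obtain pure approximate equilibria by sampling from a mixed equilibrium. Goldberg and Katzman [GK22] derandomize this for polymatrix games, and derive hardness by replacing players with populations. We use both of their steps. At constant $\epsilon$, the population step needs a game whose *mixed* equilibria are hard to approximate within a constant. To our knowledge, no such result was available for coordination games.

**Coordination and Congestion Games.** The complexity of mixed equilibria in these games was raised in [CD11, DP11]. After Fearnley et al. [FGHS22] characterized CLS, Babichenko and Rubinstein [BR21] proved CLS-completeness for congestion games. Anagnostides, Panageas and Yan [APY26] recently proved it for two-action coordination games, which is the result closest to ours. These theorems concern exact equilibria or exponentially small error.

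Constant-factor approximation has mostly been studied for pure equilibria. It is PLS-complete in congestion games with unrestricted latencies [SV08]. Some constant factors are achievable in polynomial time for linear congestion games [CFGS11] and for cut and party affiliation games [BCK10, CJ23].

**Techniques.** We borrow geometrically decreasing weights from Krentel [Kre90], purification trees from [DFHM24], and proof composition from [AS98, ALMSS98]. Our arithmetization follows [ABSSW25]. The min-max construction in Lemma 4.2 is due to Bernasconi and Castiglioni [BC26]; we check that it tolerates constant average error when started from a robust instance. Such instances are supplied by the PCP theorem for PPAD, conjectured in [BPR16] and proved in the recent preprint [Ope26]. Our hardness results depend on that theorem.

### 1.2 Our Contributions

We settle the complexity of the following problem for a small constant $\epsilon$.

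> *Given a coordination game, find a possibly mixed profile at which no player can gain more than an $\epsilon$ fraction of the total weight of her own edges.*

Theorem 3.1 shows that it is CLS-complete, as is its pure version in Lipschitz games. Corollary 3.5 transfers this to the usual multiplicative approximation in linear congestion games. Corollary 3.6 shows that hardness survives a constant relative perturbation of every payoff.

It matters that each player is measured on her own scale. If all are measured on the scale of the heaviest, improving moves reach an approximate equilibrium quickly, but it says nothing about the light players.

There are two obstacles. First, in a potential game information passes easily from heavy players to light ones, but a reduction must also send it back. Under constant error, a heavy player can ignore much lighter ones altogether. We carry information upward one constant factor at a time. Heavier players copy a string from lighter ones and are paid for keeping it if it passes a PCP test. Between rounds, the string is repaired.

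Second, mixed equilibria include saddle points, at which players are stuck between keeping and discarding a string. Eliminating them all would give $\mathrm{PLS}\subseteq\mathrm{PPAD}$. We instead make them hard to find. At a saddle point, an unstable direction behaves like a *maximizing* player. We attach many such directions, very weakly, to the maximizing side of a hard min-max problem (Lemma 4.3). Every equilibrium then either solves that problem or has enough unstuck players to carry the information.

## 2 Preliminaries

We use the following notation.

- A *register* is a vector of variables in $[0,1]$, with a probability distribution $\nu$ on its coordinates. The distribution is uniform unless specified.
- We write $\langle z,z'\rangle=\sum_i\nu_iz_iz'_i$ and $\|z\|^2=\langle z,z\rangle$. The *distance* between $z$ and $z'$ is $\sum_i\nu_i|z_i-z_i'|$.
- The smooth step $\chi_{a,b}(x)$ is $0$ for $x\le a$ and $1$ for $x\ge b$. In between it is $3t^2-2t^3$, where $t=(x-a)/(b-a)$.
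- For $t\in[0,1]$, let $\mathrm{gap}(t,g)=\max_{t'\in[0,1]}(t-t')g$. This is nonnegative, affine in $t$, and $1$-Lipschitz in $g$.

### 2.1 Basic Game Theoretic and Complexity Concepts

A player's *regret* is the most she can gain by deviating. An *$\epsilon$-ANE* is a possibly mixed profile with all regrets at most $\epsilon$. An *$\epsilon$-PNE* is a pure $\epsilon$-ANE.

We use the identity $\mathrm{CLS}=\mathrm{PPAD}\cap\mathrm{PLS}$ [FGHS22], and one hard problem for each of the two classes.

**Definition 1 (LocalOpt).** Given circuits $\mathrm{val}:\{0,1\}^n\to\{0,\dots,2^K-1\}$ and $\mathrm{next}:\{0,1\}^n\to\{0,1\}^n$, find $u$ with $\mathrm{val}(\mathrm{next}(u))\le\mathrm{val}(u)$.

This problem is PLS-complete [JPY88, DP11].

**Definition 2 ($\delta$-Pure-Circuit).** Nodes take values in $\{0,1,\bot\}$, and each node is the output of exactly one gate. A NOT, NAND or NOR gate requires the correct output whenever its Boolean inputs determine it. A PURIFY gate has one input and two outputs. At least one output must be Boolean, and both must equal the input if the input is Boolean. The task is to satisfy all but a $\delta$ fraction of the gates.

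**Theorem 2.1** ([Ope26], in the equivalent form given by [DFHM26, Theorem 2.2])**.** *For some constant $\delta>0$, $\delta$-Pure-Circuit is PPAD-hard, even when every node is the input of exactly one gate.*

We also need two standard tools.

**Theorem 2.2** (Assignment testers [BGHSV06, Din07])**.** *There are a constant $\kappa\in(0,1]$ and a polynomial-time map from circuits to 3-CNFs, on the circuit's inputs and auxiliary bits, with two properties. An accepted input can be extended in polynomial time to a satisfying assignment. Every assignment whose input part has distance $\theta$ from the accepted inputs violates at least a $\kappa\theta$ fraction of the clauses.*

**Theorem 2.3** (Low-degree test [ALMSS98, FS95])**.** *There is a constant $c_0$ with the following property. Let $\mathbb F$ be a prime field with $|\mathbb F|\ge c_0D^3$, and let $T:\mathbb F^M\to\mathbb F$. Suppose that, for uniform $a,b\in\mathbb F^M$, the function $\tau\mapsto T(a+\tau b)$ has expected relative Hamming distance $\theta$ from the polynomials of degree at most $D$. Then $T$ is within $c_0\theta$ of a polynomial of total degree at most $D$.*

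### 2.2 Lipschitz Coordination Games

**Definition 3 (Coordination Games).** There are $N$ players, each with actions $\{0,1\}$, on the vertices of a graph. Edge $\{i,j\}$ pays the same nonnegative rational amount $A_{ij}(a_i,a_j)$ to both ends. Its *weight* $w_{ij}$ is the largest entry of $A_{ij}$. Player $i$ has *stake* $W_i=\sum_jw_{ij}>0$ and payoff
$$u_i(\mathbf a)=\frac1{W_i}\sum_jA_{ij}(a_i,a_j)\in[0,1].$$
The game is *$\lambda$-Lipschitz* if changing $a_j$ changes $u_i$ by at most $\lambda$ whenever $j\ne i$. This can be checked in polynomial time.

**Definition 4.** $\epsilon$-MixedCG is the problem of finding an $\epsilon$-ANE of a coordination game. $(\epsilon,\lambda)$-PureLCG is the problem of finding an $\epsilon$-PNE of a $\lambda(N)$-Lipschitz coordination game.

## 3 Results

**Theorem 3.1 (Main Result).** *There is a constant $\epsilon>0$ such that*

*(a) $\epsilon$-MixedCG is CLS-complete;*

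*(b) for every constant $\alpha\in(2/3,1)$, $(\epsilon,N^{-\alpha})$-PureLCG is CLS-complete.*

### 3.1 Containment in CLS

**Lemma 3.2.** *For every constant $\epsilon>0$, both problems in Theorem 3.1 belong to CLS.*

*Proof.* A local maximum of $\sum_{\{i,j\}}A_{ij}(a_i,a_j)$ is an exact pure equilibrium, so both problems are in PLS. The first is in PPAD because the game is polymatrix [DGP09]. By [GK22, Theorem 3.2], finding an $\epsilon$-PNE of a $\lambda$-Lipschitz polymatrix game is in PPAD when $\lambda=1/\mathrm{poly}(N)$ and $\epsilon=\lambda\cdot\omega(N^{2/3})$. This covers the second. ∎

### 3.2 Hardness for CLS

#### Energies

We first work with potentials that are more flexible than quadratic ones.

**Definition 5 (Formulas).** A *formula* $e$ is a rooted tree whose leaves are variables in $[0,1]$. An inner node either takes a rational convex combination of any number of children, or applies a function $\varphi:\mathbb R^k\to\mathbb R$ with locally Lipschitz gradient to its $k$ children.

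Walk down from the root, following the coefficients at nodes of the first kind and choosing a uniform child at nodes of the second kind. The *influence* $\mu_e(i)$ is the probability of ending at variable $i$. A family of formulas is *bounded* if its depth is bounded and only finitely many functions $\varphi$ occur.

By induction on depth, formulas in a bounded family satisfy
$$|e|=O(1),\qquad |\partial_ie|=O(\mu_e(i)).\tag{1}$$

**Definition 6 (Energies).** A *term* is a product $a\cdot e$, where $a>0$ is rational and the formula $e$ satisfies $|\partial_ie|\le\mu_e(i)$ on the cube. Its *weight* at variable $i$ is $a\mu_e(i)$. An *energy* $E$ is a sum of terms, and $\mathrm{wt}(i)$ is their total weight at $i$. A point $x$ is *$\epsilon$-stationary* if, for every $i$,
$$x_i>0\ \Rightarrow\ \partial_iE(x)\le\epsilon\,\mathrm{wt}(i),\qquad x_i<1\ \Rightarrow\ \partial_iE(x)\ge-\epsilon\,\mathrm{wt}(i).$$

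By (1), a formula from a bounded family becomes a term after a constant factor is moved into $a$. We do this without comment.

**Theorem 3.3.** *There are a bounded family, a constant $\epsilon_0>0$, and a polynomial-time algorithm that maps an instance $\mathcal I$ from Theorem 2.1 and an instance $\mathcal J$ of LocalOpt to an energy over that family. Every rational $\epsilon_0$-stationary point of this energy yields, in polynomial time, a solution of $\mathcal I$ or of $\mathcal J$.*

We prove this in Section 4. The next lemma converts energies into games.

**Lemma 3.4.** *For every bounded family and $\epsilon_0>0$ there is $\epsilon>0$ with the following property. Every energy $E$ over the family can be converted in polynomial time into a coordination game whose $\epsilon$-ANEs yield $\epsilon_0$-stationary points of $E$.*

*Proof.* For a polynomial $P$, let the *mass* $m_i(P)$ be the sum of the absolute coefficients of the monomials containing variable $i$.

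**Step 1: Energy to polynomial.** Replace each function $\varphi$ by a fixed rational polynomial that is $\eta_0$-close to it, in value and gradient, on a sufficiently large box. By induction on depth, the value of each formula changes by $O(\eta_0)$ and its $i$th derivative by $O(\eta_0)\mu_e(i)$. For a small constant $\eta_0$ we obtain a polynomial $P$ with
$$|\partial_iE-\partial_iP|\le\tfrac12\epsilon_0\,\mathrm{wt}(i).$$
Its degree is at most a constant $K$, so it can be expanded in polynomial time. Moreover $m_i:=m_i(P)=O(\mathrm{wt}(i))$. To see this, replace all coefficients of the approximating polynomials by their absolute values, and apply (1) at the all-ones point.

**Step 2: Polynomial to quadratic.** By polarization, a nonconstant monomial with coefficient $a$ is a sum of at most $2^K$ expressions $a'\psi(\ell(x))$. Here $0<a'\le|a|$, $\psi(t)=\pm t^k$ with $k\le K$, and $\ell$ is a signed sum of the monomial's $k$ factors.

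Choose a constant $A$ such that $g(t)=2At-\psi'(t)$ is strictly increasing on $[-K,K]$. Let $1/\eta$ be a large integer, and let $\theta$ range over the multiples of $\eta$ in $[-K,K)$. Using fresh variables $b_\theta$, replace $\psi(\ell)$ by
$$A\ell^2-g(-K)\,\ell-\sum_\theta\big(g(\theta+\eta)-g(\theta)\big)\,b_\theta\,(\ell-\theta).\tag{2}$$
The mass of $x_i$ remains $O(m_i)$, with a constant independent of $\eta$.

**Step 3: Quadratic to game.** Substitute $x_i=\frac1L\sum_{l=1}^Lp_{il}$ for a large constant $L$, and delete the squares $p_{il}^2$. This gives a multilinear quadratic $Q$ in which $p_{il}$ has mass $O(m_i/L)$.

Make each variable occurring in $Q$ a player, and read its value as her probability of playing $1$. A monomial $q\,a_va_{v'}$ becomes an edge paying $|q|-q\,a_va_{v'}$. A monomial $q\,a_v$ becomes an edge to a dummy player, paying $|q|-q\,a_v$. The stake of $v$ is at most twice its mass, so in an $\epsilon$-ANE every variable $v$ satisfies
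$$\mathrm{gap}(v,\partial_vQ)\le2\epsilon\,m_v(Q).\tag{3}$$

For $b_\theta$, this says $|\ell-\theta|\cdot|b_\theta-\mathbf 1[\ell>\theta]|=O(\epsilon)$. At most two thresholds satisfy $|\ell-\theta|<\eta$. Hence the derivative of (2) in $\ell$ is
$$2A\ell-g(\ell)+O(\eta+\epsilon/\eta)=\psi'(\ell)+O(\eta+\epsilon/\eta).$$
It follows that $L\,\partial Q/\partial p_{il}=\partial_iP(x)+O(\eta+\epsilon/\eta+1/L)\,m_i$.

Apply (3) to $p_{il}$ and average over $l$. For any constant $\xi\in(0,1/2)$, suitable choices of $\eta$, $L$ and $\epsilon$ give $\mathrm{gap}(x_i,\partial_iP(x))\le\xi^2m_i$. Thus $\partial_iP(x)\le\xi m_i$ if $x_i>\xi$, and $\partial_iP(x)\ge-\xi m_i$ if $x_i<1-\xi$.

Round each coordinate within $\xi$ of an endpoint to that endpoint. This changes $\partial_iP$ by at most $K^2\xi m_i$. For small $\xi$, the rounded point is $\epsilon_0$-stationary for $E$. ∎

#### Proof of Hardness

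*Proof of Theorem 3.1.* An instance of a problem in $\mathrm{PPAD}\cap\mathrm{PLS}$ reduces both to an instance $\mathcal I$ and to an instance $\mathcal J$, and a solution of either solves it. Theorem 3.3 and Lemma 3.4 therefore give hardness in (a).

For (b), use the induced population game of [AS13, GK22]. Fix an integer $k\ge\alpha/(1-\alpha)$ and replace every player by $L=N^k$ copies. Let every copy of $i$ play $A_{ij}$ with every copy of $j$. The result is a coordination game with $NL$ players and Lipschitz value at most $1/L\le(NL)^{-\alpha}$. Each copy receives her original's payoff against the population averages. So the averages in an $\epsilon$-PNE form an $\epsilon$-ANE of the original game.

Lemma 3.2 completes the proof. ∎

In a linear congestion game, each action is an explicitly listed set of resources. Each resource charges its users a nonnegative coefficient times their number. A profile is *$(1+\epsilon')$-approximate* if no player's expected cost exceeds $1+\epsilon'$ times that of her best response.

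**Corollary 3.5.** *For some constant $\epsilon'>0$, finding a $(1+\epsilon')$-approximate mixed equilibrium of a linear congestion game is CLS-complete. This holds with two actions per player and at most two possible users per resource.*

*Proof.* These are polymatrix potential games, so exact equilibria can be found both in PPAD [EY10] and in PLS.

For hardness, start from a coordination game. For each edge $\{i,j\}$ and action pair $(a,a')$, create a resource with coefficient $c_{aa'}=w_{ij}-A_{ij}(a,a')$. It is used by action $a$ of $i$ and action $a'$ of $j$. Also give action $a$ of $i$ a private resource with coefficient $2w_{ij}-c_{a0}-c_{a1}\ge0$, and treat $j$ symmetrically. The cost of player $i$ is then $W_i(3-u_i)$. Hence a $(1+\epsilon/3)$-approximate equilibrium is an $\epsilon$-ANE. ∎

**Corollary 3.6.** *Given a coordination game, it is CLS-hard to find an exact equilibrium of any game obtained by multiplying each entry $A_{ij}(a,a')$ by its own factor in $[1-\epsilon/2,1+\epsilon/2]$. This holds even if the solver chooses the factors.*

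*Proof.* Player $i$'s unscaled payoffs move by at most $\epsilon W_i/2$, so such an equilibrium is an $\epsilon$-ANE of the given game. ∎

## 4 Construction of the Hard Energy

We now prove Theorem 3.3. Fix $\mathcal I$ and $\mathcal J$, of total size $n$. The constant $\epsilon_0$ is chosen last, and "stationary" means $\epsilon_0$-stationary. All functions below are piecewise rational, so they can be evaluated exactly.

### 4.1 Devices

A *device* is a list of terms. Its variables are either *inputs* or *its own*, and some of its own variables are *outputs*. Other devices may mention its own variables only if they are outputs.

A list of terms puts *load* at most $\ell$ on a register if its weight at coordinate $i$ is at most $\ell\nu_i$. Its partial derivative there is then also at most $\ell\nu_i$ in absolute value.

A device has *strength* $s$ if its guarantee holds at every stationary point of every energy that contains it and whose other terms put load at most $s$ on each output register. Its *loss* is its load on its inputs divided by its strength. Scaling a device scales both quantities, so devices can be connected in series and their losses multiply.

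**Lemma 4.1.** *The following devices exist.*

*(a) For a formula $e$ from a bounded family and a constant $\eta>0$, a* threshold gate *with strength $\Omega(1)$ and weight $O(\mu_e(i))$ at input $i$. It outputs $1$ if $e\ge\eta$ and $0$ if $e\le-\eta$.*

*(b) For a Boolean circuit of size $S$, a device that evaluates it exactly on Boolean inputs. It has weight $O(1)$ at each input bit and strength $2^{-O(S)}$.*

*(c) A* splitter *with one input $x$, $k$ outputs and loss $2^{O(k)}$. At most one output is non-Boolean. All outputs are $0$ if $x\le0.3$, and all are $1$ if $x\ge0.7$.*

*Proof.* For (a), use the term $-b\,e$ with output $b$. If $|e|\ge\eta$, an outside load of $\eta/2$ leaves a derivative of size at least $\eta/2$ with the intended sign. This forces $b$ to the correct endpoint.

For (b), implement AND, OR and NOT by threshold gates. Scale the $t$th gate in topological order by $C^{-t}$, for a large constant $C$. Note that AND, implemented with $e=a+a'-3/2$, outputs $0$ whenever one input is $0$, even if the other is fractional.

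For (c), apply two threshold gates to $x$, with $e=x-0.4$, $e=x-0.6$ and $\eta=0.1$. At least one of their outputs is Boolean. A binary tree of such pairs has at most one non-Boolean value on each level. Scale its gates as in (b). ∎

### 4.2 A Robust Min-Max Problem

**Lemma 4.2.** *There are constants $\zeta,B>0$ such that from $\mathcal I$ we can build, in polynomial time, a function $f:[0,1]^d\times[0,1]^d\to\mathbb R$ with the following properties.*

*(a) $f/d$ is a formula from a bounded family, every variable has influence $O(1/d)$, and all partial derivatives of $f$ lie in $[-B,B]$.*

*(b) A solution of $\mathcal I$ can be computed from any point $(X,Y)$ with*
$$\frac1d\sum_{j=1}^d\Big(\mathrm{gap}(X_j,\partial_{X_j}f)+\mathrm{gap}(Y_j,-\partial_{Y_j}f)\Big)\le\zeta.\tag{4}$$

*Proof.* **Step 1: A fixed point problem.** Let $V$ be the set of nodes of $\mathcal I$. Define $F:[0,1]^V\to[0,1]^V$ as follows. At the output of a logical gate, $F$ is the gate's multilinear extension, applied to $\chi_{0.1,0.9}$ of its inputs. At the outputs of a PURIFY gate, $F$ is $\chi_{0.1,0.5}$ and $\chi_{0.5,0.9}$ of its input.

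Read values at most $0.1$ as $0$, values at least $0.9$ as $1$, and the rest as $\bot$. Call $v$ *correct* at $p$ if $F_v(p)\in\{0,1\}$ implies $|p_v-F_v(p)|\le0.1$. A gate with correct outputs is satisfied. So $p$ solves $\mathcal I$ if at most a $\delta/2$ fraction of nodes are incorrect.

Put $u(p)=F(p)-p$ and $\delta_0=\delta/200$. Then $p$ solves $\mathcal I$ if $\|u(p)\|^2\le\delta_0$. Since fan-in and fan-out are bounded, the Jacobian $J$ of $u$ has operator norm at most a constant $L$.

**Step 2: The function.** Let $K$ be a large constant and $\theta=(\delta_0/(2L+4))^2$. For every node $v$ and integer $k$ with $|k|\le K^2$, take registers $x^{vk},y^{vk}\in[0,1]^V$. These make up $X$ and $Y$. Put
$$e^{vk}=y^{vk}-x^{vk},\qquad D_{vk}=\|e^{vk}\|^2,\qquad H_{vk}=\langle u(x^{vk}),e^{vk}\rangle.$$
Writing bars for averages over $k$, define
$$p_v=\chi_{\theta/4K,\;\theta/2K}(\bar D_v),\qquad a_v=F_v(p),\qquad \frac fd=\mathbb E_{v,k}\Big[a_vH_{vk}+\frac kKD_{vk}\Big].$$
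Property (a) follows from bounded fan-out and (1).

Fix $(v,k)$ and drop these indices. Differentiation gives
$$\nabla_yf=a\,u(x)+2me,\qquad\nabla_xf=-a\,u(x)-2me+aJ^{\top}e,$$
where
$$m=\frac kK+\Delta_v,\qquad\Delta_v=\chi'_{\theta/4K,\;\theta/2K}(\bar D_v)\sum_{v'}\bar H_{v'}\,\partial_vF_{v'}(p).$$
Let $R$ be the average of the summands of (4) that belong to this pair. Considering the moves $y\to x$ and $x\to y$, and using $|H|\le\sqrt D\le1$, we get
$$2|m|D\le R+a(L+1)\sqrt D.\tag{5}$$
If $a=1$ and $|m|\le1$, the move $x\to F(x)$ gives
$$\|u(x)\|^2\le R+(L+2)\sqrt D.\tag{6}$$

**Step 3: Decoding.** We may assume that no $x^{vk}$ solves $\mathcal I$. Call a node *sound* if $R\le K^{-4}$ for all its pairs. At a sound node, (5) gives
$$\sqrt D\le K^{-4}+\min\{1,(L+2)/|m|\}.$$
As $k$ varies, $m$ runs through $2K^2+1$ values spaced $1/K$ apart. Therefore $|\bar H_v|=O(\log K/K)$, whatever $\Delta_v$ is.

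Suppose that $v$ is sound, and so are the at most two nodes $v'$ for which $F_{v'}$ depends on $v$. Then $|\Delta_v|=O(\log K)\le K-1$.

- If $a_v=1$, at least $2K$ values of $k$ have $|m|\le1$. Each has $D\ge\theta$ by (6). So $\bar D_v\ge\theta/2K$ and $p_v=1$.
- If $a_v=0$, all but two values of $k$ have $|m|\ge1/K$. Each of these has $D\le K^{-3}$ by (5). So $\bar D_v\le2K^{-2}\le\theta/4K$ and $p_v=0$.

Thus $v$ is correct at $p$. By (4), at most a $\zeta K^4(2K^2+1)$ fraction of nodes are unsound, and each excludes at most three nodes from this argument. For small $\zeta$, the point $p$ solves $\mathcal I$. ∎

By adding disjoint copies of $f$, we may take $d$ larger than any given polynomial in $n$. Put $\gamma=\zeta/(16B)$.

Our energy will contain polynomially many copies of $f$. If any copy satisfies (4) at the given stationary point, we have solved $\mathcal I$. **All guarantees below assume that none does.**

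### 4.3 Gaining Weight

A *test* is a formula $c(x,w)$ from a fixed bounded family, where $x$ and $w$ are registers. Its influence on each coordinate must be at most a constant times that coordinate's probability. By (1), a test is $O(1)$-Lipschitz in the maximum norm. We write $\nu$ for the distribution of $w$ and of all registers of the same shape.

**Lemma 4.3 (Main Technical Lemma).** *For every test $c$ and constant $G$, there is a device with inputs $x,z_1,\dots,z_{2d}$ and outputs $o_1,\dots,o_d$, of size polynomial in $d$ and the size of $c$. It has strength $1$, load $O(d)$ on $x$, and load at most $1/G$ on each $z_j$. If at least $\gamma d$ inputs satisfy $c(x,z_j)\le-1$, then at least $3\gamma d$ outputs satisfy $c(x,o_j)\le3$.*

*Proof.* **Step 1: Construction.** There are $d$ groups. Each is adjacent to $m=O(1)$ of the inputs $z_j$, and each input is adjacent to at most $m$ groups. We require every set of $\gamma d$ inputs to be adjacent to all but $\gamma d$ groups. To arrange this, take a constant-degree expander on $[d]$ whose nontrivial normalized eigenvalues have absolute value below $\gamma/2$. Join group $j$ to $z_{j'}$ and $z_{d+j'}$ for each neighbor $j'$, and apply the expander mixing lemma.

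Choose constants
$$1/m\gg\rho\gg\sigma\gg\tau\gg r\gg\epsilon_0$$
in this order. Consider one group, and relabel its inputs $z_1,\dots,z_m$. It owns registers $w_1,\dots,w_m,o$ and *switches* $s_1,\dots,s_m\in[0,1]$. With $p_k(s)=s_k\prod_{l<k}(1-s_l)$, its energy is
$$U=\sum_k\Big(s_k\,c(x,w_k)-\frac{s_k^2}2\Big)+\rho\Big\|o-\sum_kp_k(s)w_k\Big\|^2+\sigma\sum_k\|w_k-z_k\|^2.$$
Let $h=\nabla_sU$ and $H=\nabla_s^2U$. Then
$$h_k=c(x,w_k)-s_k+O(\rho),\qquad H=-I+O(\rho).$$
Define
$$\omega_k=s_k(1-s_k),\qquad Z=-\frac1{r^2}\sum_k\omega_kh_k,\qquad\phi(Z)=\frac12+\frac Z{2(1+|Z|)}.$$
Let $U_j,Z_j$ be these quantities for group $j$, and put $Y_j=\phi(Z_j)$. With fresh variables $X_1,\dots,X_d$, the device is
$$\sum_jU_j+r^3f(X,Y).$$

Each $h_k$ is a formula from a bounded family, so the last summand is too, up to scaling. The weights are at most a constant at each switch and each $X_j$, and at most a constant times $\nu_i$ at each coordinate of an owned register. The load on $x$ is at most a constant times $d$. These constants may depend on $r$. We take $\epsilon_0$ so small that the stationarity tolerances are at most $r^4$ and $r^4\nu_i$, respectively.

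In the rest of the proof, $O(\cdot)$ is independent of $\rho,\sigma,\tau,r$. The summand $r^3f$ has derivative $O(r)$ in each switch, and $O(r\nu_i)$ in each coordinate of an owned register. We allow outside load $\rho^2$ on each output.

**Step 2: Many groups are decided.** Call a group *decided* if each of its switches is within $\tau$ of $0$ or $1$. We claim that at least $4\gamma d$ groups are decided.

Consider an undecided group $j$, so that $\sum_k\omega_k^2\ge\tau^2/4$. Put
$$g=\partial_{Y_j}f,\qquad\theta=rg\,\phi'(Z),\qquad t_k=1-\theta(1-2s_k)=1+O(r).$$
The derivative of the whole energy in $s_k$ is exactly
$$t_kh_k-\theta(H\omega)_k.$$
If $\omega_k\ne0$, then $s_k$ is interior, so this derivative has absolute value at most $r^4$. Multiply by $\omega_k/t_k$ and sum over $k$:
$$r^2Z=-\theta\sum_k\frac{\omega_k(H\omega)_k}{t_k}+O(r^4).$$
Since $H=-I+O(\rho)$, the sum is at most $-\frac12\sum_k\omega_k^2$. Hence
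$$|Z-Ag\,\phi'(Z)|\le1\qquad\text{for some }A\ge\tau^2/(8r).\tag{7}$$

Let $R=1+2B/\zeta$. There are three cases.

- If $|Z|\le R$, then (7) gives $|g|\le(R+1)/(A\phi'(R))\le\zeta/4$, because $r$ is small.
- If $Z>R$, then (7) gives $g>0$, while $1-Y_j\le1/(2R)$.
- If $Z<-R$, then $g<0$, while $Y_j\le1/(2R)$.

In every case $\mathrm{gap}(Y_j,-g)\le\zeta/4$. An undecided group therefore acts as an approximately stationary *maximizer* of $f$.

For a decided group this gap is at most $B$. Each $X_j$ occurs only in $r^3f$, so $\mathrm{gap}(X_j,\partial_{X_j}f)\le r\le\zeta/2$. If fewer than $4\gamma d$ groups were decided, the left side of (4) would be at most $\zeta/2+\zeta/4+4\gamma B=\zeta$. This has been excluded, and the claim follows.

**Step 3: Decided groups give good outputs.** Under the hypothesis of the lemma, at least $3\gamma d$ decided groups have an input $z_k$ with $c(x,z_k)\le-1$. Fix one such group.

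Suppose $s_k\le\tau$. Since $p_k(s)\le s_k$, all terms except $\sigma\|w_k-z_k\|^2$ have derivative $O(\tau\nu_i)$ in coordinate $i$ of $w_k$. Stationarity gives $\|w_k-z_k\|_\infty=O(\tau/\sigma)$, so $c(x,w_k)\le-1/2$. The derivative in $s_k$ is then at most $-1/2+O(\rho)$. This forces $s_k=1$, a contradiction.

So some switch is at least $1-\tau$. Let $s_l$ be the first such switch. Since $s_l>0$, stationarity gives $c(x,w_l)\le1+O(\rho)$. Also $p_l(s)\ge1-m\tau$ and $\sum_kp_k(s)\le1$. Stationarity in $o$, under outside load $\rho^2$, now gives $\|o-w_l\|_\infty=O(\rho)$. Hence $c(x,o)\le3$.

The device has strength $\rho^2$ and load $O(\sigma)$ on each $z_j$. Choose $\sigma\ll\rho^2/G$ and scale by $\rho^{-2}$. ∎

### 4.4 Proofs That Can Be Repaired

Lemma 4.3 gains weight but loses quality: the test value may rise from $-1$ to $3$. We now build a test for which quality can be restored at constant loss.

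Put $\beta=\kappa/10^5$. Let $\mathcal C$ be a binary code of relative distance at least $1/20$. Let $C(y,u)$ be a NAND circuit with at most $S$ wires that accepts only if $y\in\mathcal C$. We assume that $S$ is large and that the output wire comes from a gate.

#### Arithmetization

Over a prime field $\mathbb F$, wire values form an accepting computation exactly when

- $a_i^2-a_i=0$ for each input wire $i$;
- $a_ia_j+a_k-1=0$ for each gate with inputs $i,j$ and output $k$;
- $a_o-1=0$ for the output wire $o$.

Attach these equations to the distinct triples $(i,i,i)$, $(i,j,k)$ and $(o,o,o)$.

Identify the wires with points of a set $V\subseteq\mathbb F^m$. We use one of two settings, each with a degree parameter $D$ and polynomials $g_1,\dots,g_k$ that vanish on $V^3$.

- **Short.** Take $h=\lceil\log_2S\rceil$, $m=\lceil\log S/\log h\rceil$, $V=\{0,\dots,h-1\}^m$ and $D=mh$. For each of the $3m$ coordinates $\xi$, take the polynomial $\prod_{a=0}^{h-1}(\xi-a)$.
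- **Long.** Take $m=S$ and $D=1$, and let $V$ be the standard basis. Take a basis of the polynomials of degree at most $5$ that vanish on $V^3$.

In both settings, functions on $V$ extend to polynomials of degree at most $D$, and functions on $V^3$ to polynomials of degree at most $3D$. Every polynomial of degree at most $5D$ that vanishes on $V^3$ equals $\sum_ih_ig_i$, with all $h_i,g_i$ of degree at most $5D$. In the short setting this follows by division in each variable.

Let $q=|\mathbb F|$ lie between $c_1D^3$ and $2c_1D^3$, for a large absolute constant $c_1$. Put $M=3m+k$. The short setting has $q=\mathrm{polylog}(S)$ and $q^M=\mathrm{poly}(S)$. The long setting has $q=O(1)$ and $q^M=2^{\mathrm{poly}(S)}$.

Extend the three coefficients of the equations to polynomials $\psi_1,\psi_2,\psi_3$ of degree at most $3D$, using zero on unused triples. For a polynomial $T$ on $\mathbb F^{3m}\times\mathbb F^k$, put $A(p)=T(p,0,0,0)$. Consider the following identity in $t=(t_1,t_2,t_3)$:
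$$T(t,g(t))-T(t,0)=\psi_1(t)A(t_1)A(t_2)+\psi_2(t)A(t_3)+\psi_3(t).\tag{8}$$
Call $T$ *valid for $y$* if it has degree at most $6D$, satisfies (8) everywhere, and has $A$ equal to $y$ on the wires of $y$.

The left side of (8) vanishes on $V^3$. So a valid $T$ contains an accepting computation, and in particular a string $u$ with $C(y,u)=1$. Conversely, extend an accepting computation to $A$ and write the right side of (8) as $\sum_ih_ig_i$. Then $T(t,z)=A(t_1)+\sum_ih_i(t)z_i$ is valid. Both conversions take time $\mathrm{poly}(q^M)$.

If $\deg T\le6D$, both sides of (8) have degree at most $30D^2\le q/2$. Thus (8) either holds everywhere or fails for at least half of all $t$.

#### The Test

Encode field elements by Hadamard codewords of length less than $2q$. The *table* of $T$ lists the encodings of all its values.

Five points $a_1,\dots,a_5\in\mathbb F^M$ and a direction $b\in\mathbb F^M$ determine a *block*: the table entries at $a_i+\tau b$, for $i\in[5]$ and $\tau\ne0$. For uniform $b$, a uniform position of the block is a uniform position of the table.

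Let $\mathcal B$ be the code of blocks that encode five univariate polynomials of degree at most $6D$. It has relative distance at least $\frac15\cdot\frac12\cdot\frac12=\frac1{20}$. Circuits of size $\mathrm{poly}(q)$ recognize it, and decode it from distance $1/100$ by symbolwise decoding followed by Reed–Solomon decoding.

There are three kinds of *checks*. Each has a uniform direction $b$ and requires its block to lie in $\mathcal B$.

1. All five points equal a uniform point $a$. Nothing more is required.
2. The points are the five arguments of $T$ in (8), for uniform $t$. The values of the five polynomials at $0$ must satisfy (8).
3. For a position $i$ of $y$ and a bit $\sigma$, all five points are $(p,0,0,0)$, where $p$ is the wire of $y_i$. The first polynomial must have value $\sigma$ at $0$.

Apply Theorem 2.2 to every check, with separate auxiliary bits. A *proof* $w$ consists of a table and all auxiliary bits that occur in clauses.

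Extend the violation of a clause to $[0,1]$ as the product of its negated literals. Let $v_1(w)$, $v_2(w)$ and $v_{i,\sigma}(w)$ be the average violations of a random clause in a random check of the corresponding kind. Let $v_0(w)$ be the average of $w_j(1-w_j)$ over the table. For a large absolute constant $\Lambda$, define
$$c(x,w)=\Lambda(v_0+v_1+v_2)+\frac1\beta\,\mathbb E_i\big[x_iv_{i,1}+(1-x_i)v_{i,0}\big]-2.$$
Give $w$ the distribution $\nu$ proportional to the influences in $c$. Then $c$ is a test, and its family does not depend on $C$ or on the setting. On the table, $\nu$ is at least a constant times the uniform distribution. The total mass of the auxiliary bits of a check is at most a constant times the probability of that check within its kind.

The *perfect proof* of a valid $T$ consists of its table, the honest auxiliary bits for checks that hold, and zeros for the other checks. Each auxiliary bit is computed from its block by a circuit of size $\mathrm{poly}(q)$. Call $w$ *acceptable* if $c(x,w)\le4$.

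**Lemma 4.4.** *Suppose $x$ is within distance $\beta$ of $y^*\in\mathcal C$.*

*(a) The perfect proof of a polynomial valid for $y^*$ has $c(x,w)\le-1$.*

*(b) The table of an acceptable $w$ is within $\beta/4$ of the table of a polynomial $T$ valid for $y^*$.*

*Proof.* For (a), we have $v_0=v_1=v_2=v_{i,y^*_i}=0$. The expectation in $c$ is therefore at most $\beta$.

For (b), we have $v_0,v_1,v_2\le6/\Lambda$, and the expectation is at most $6\beta$. Round $w$ to a nearest Boolean vector $\bar w$. This moves the table by at most $2v_0$. A clause violated by $\bar w$ has violation at least $1/8$ at $w$. So blocks of $\bar w$ of the first kind have average distance at most $8v_1/\kappa$ from $\mathcal B$.

Decode each entry to the field element with the nearest encoding. Entries move by $O(1/\Lambda)$ on average. An entry at distance less than $1/4$ from an encoding decodes to that element, so the resulting function has average distance $O(1/\Lambda+1/q)$ from degree $6D$ on lines. By Theorem 2.3, there is a polynomial $T$ of degree at most $6D$ whose table is within $O(1/\Lambda+1/q)\le\beta/4$ of those of $w$ and $\bar w$.

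Fix all parameters of a check except its direction. Whether $T$ passes does not depend on the direction. If it fails, its block is at distance at least $1/20$ from every accepted block. The block of $\bar w$ then has expected distance at least $1/20-\beta/4\ge1/40$ from the accepted blocks. So the expected violation at $w$ is at least $\kappa/320$.

If (8) failed, we would have $v_2\ge\kappa/640>6/\Lambda$. Hence $T$ is valid for some $y\in\mathcal C$. For every $i$ we have $v_{i,1-y_i}\ge\kappa/320$, so the expectation in $c$ is at least $\kappa/320$ times the distance from $x$ to $y$. If $y\ne y^*$, this is at least $\kappa/12800>6\beta$. Therefore $y=y^*$. ∎

#### Repair

**Definition 7 (Evaluators).** An *evaluator* for a Boolean function $\varphi$ on a code is a device of constant loss with one output. It outputs $\varphi(y)$ whenever its input is within distance $\beta$ of a codeword $y$.

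**Lemma 4.5.** *Suppose that the functions on $\mathcal B$ with circuits of size $\mathrm{poly}(q)$ have evaluators. Then there is a* repair device *of constant loss which, in the situation of Lemma 4.4(b), maps $w$ to the perfect proof of $T$.*

*Proof.* First restore the table. Consider a table bit at point $a$. For every direction $b$, apply an evaluator to the block with all five points equal to $a$. Let it return the corresponding bit of the encoded value at $0$. By Markov's inequality, at least $3/4$ of these blocks are within $\beta$ of the block of $T$. A threshold gate on the average output therefore recovers the bit exactly.

Scale this arrangement by the bit's mass $\nu_i$. Averaging over $b$ spreads its weight uniformly over the input table. Summed over all table bits, the load on $w$ is $O(1)$.

Next compute each auxiliary bit from its block in the restored table, using an evaluator scaled by the bit's mass. The mass belonging to a check is at most a constant times its probability, and directions are uniform. So these evaluators put load $O(1)$ on the restored table. Scale the first part by a constant so that it bears this load as well as the outside load. ∎

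### 4.5 Amplifiers

Fix a circuit $C$ and a setting as in Section 4.4, and suppose that the hypothesis of Lemma 4.5 holds.

**Lemma 4.6.** *For every $R\ge1$ there is an* amplifier *with input $x$, $2d$ input proofs called* seeds*, $d$ output proofs, and an output* flag $b$*. It has strength $\Omega(1)$ at each output proof and $\Omega(d)$ at the flag. Its load is $O(d)$ on $x$ and at most $2^{-R}$ on each seed, with constants independent of $R$. If $x$ is within $\beta$ of $\mathcal C$, then:*

*(a) if at least $\gamma d$ seeds are acceptable, then $b=1$;*

*(b) if fewer than $\gamma d$ output proofs are acceptable, then $b=0$.*

*Its size is at most $R\cdot\mathrm{poly}(d,q^M)$ times that of the largest evaluator used.*

*Proof.* A *round* applies repair devices to $2d$ proofs and feeds the results to the device of Lemma 4.3. By Lemmas 4.4 and 4.5, $\gamma d$ acceptable inputs produce at least $3\gamma d$ outputs with $c\le3$. Take $G$ to be four times the loss of repair. A round of strength $1$ then has load at most $1/4$ on each input proof.

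Connect $R$ rounds in series, using each output twice, and scale round $t$ by $2^{t-R}$. Each round bears the load of the next. The loads on $x$ form a geometric series with sum $O(d)$.

The flag is a threshold gate with $\eta=\gamma$ on
$$\frac1d\sum_j\big(1-\chi_{3,4}(c(x,o_j))\big)-2\gamma,$$
where the $o_j$ are the final outputs. This expression is at least $\gamma$ in case (a) and at most $-\gamma$ in case (b). The gate has load $O(1/d)$ on each $o_j$ and $O(1)$ on $x$, so we scale it by a small constant times $d$. ∎

The proof only compares the loads and strengths of the constituent devices. For large $R$, an amplifier's own outputs may therefore serve as seeds.

**Lemma 4.7.** *Let $\varphi$ be a Boolean function on a code of relative distance at least $1/20$. Suppose that membership in the code, decoding from distance $1/100$, and $\varphi$ all have circuits of size $\mathrm{polylog}(n)$. Then an evaluator for $\varphi$ can be built in time $\mathrm{poly}(n)$.*

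*Proof.* **Step 1: Evaluators from amplifiers.** Let $C$ accept exactly the codewords with $\varphi(y)=1$, and suppose that $C$ has amplifiers.

Apply a splitter with $2d$ outputs to each coordinate of $x$. We may assume that $d$ exceeds the length of $x$, so at least $d$ of the resulting copies are entirely Boolean. If $x$ is within $\beta$ of $y^*$, each Boolean copy is within $4\beta\le1/100$ of $y^*$. On every copy, run a circuit that decodes it and computes a perfect proof if $C$ accepts. Use the results as seeds.

Scale these splitters and circuits to put load at most $1$ on $x$. By Lemma 4.1 their strength is at least $2^{-\mathrm{poly}(d,q^M)}$. So they bear the amplifier's load for some $R=\mathrm{poly}(d,q^M)$.

If $\varphi(y^*)=1$, the flag is $1$ by Lemmas 4.4(a) and 4.6(a). If $\varphi(y^*)=0$, no proof is acceptable by Lemma 4.4(b), so the flag is $0$. The load on $x$ is $O(d)$ and the flag has strength $\Omega(d)$. Thus the loss is constant.

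**Step 2: Composition.** For circuits of constant size, apply a threshold gate to the multilinear extension of "decode, then apply $\varphi$". A random rounding of $x$ is within $1/100$ of $y^*$ with probability at least $1-100\beta\ge3/4$. So this gate is an evaluator.

For circuits of size $\mathrm{poly}(\log\log n)$, use Step 1 in the long setting. Blocks have constant size, and $q^M=2^{\mathrm{poly}(\log\log n)}\le\mathrm{poly}(n)$.

For circuits of size $\mathrm{polylog}(n)$, use Step 1 in the short setting. The functions on blocks have circuits of size $\mathrm{poly}(\log\log n)$, which the previous case covers. Each of the two applications multiplies the size by $\mathrm{poly}(n)$. ∎

In the short setting, every circuit of size $\mathrm{poly}(n)$ therefore has repair devices and amplifiers of size $\mathrm{poly}(n,R)$.

### 4.6 Proof of Theorem 3.3

We use amplifiers to hold the binary digits of the best value found for $\mathcal J$.

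**Step 1: Construction.** Let $\mathrm{Enc}$ be an efficient encoding of $K$-bit integers with relative distance at least $1/20$, such as a Reed–Solomon code concatenated with a Hadamard code. Let $C(y,(u,v))$ accept if $y=\mathrm{Enc}(v)$ and $\mathrm{val}(u)\ge v$.

Take $K$ amplifiers for $C$, with flags $b_1,\dots,b_K$. A Boolean circuit computes the input of amplifier $k$ from the earlier flags:
$$x_k=\mathrm{Enc}(b_1\cdots b_{k-1}\,1\,0\cdots0).$$
The first $d$ seeds of each amplifier are its own outputs. Its remaining seeds are the outputs of $d$ *controllers*, shared by all amplifiers.

Controller $j$ reads all flags and, through repair devices, the $j$th output of every amplifier. Let $v$ be the integer with digits $b_1\cdots b_K$. The controller is a Boolean circuit that does the following.

1. It selects the repaired proof from the last amplifier with flag $1$, and extracts its witness $u_j$. If $v=0$, it sets $u_j=0\cdots0$. Unselected proofs are masked by AND gates, so their fractional values have no effect.
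2. If $\mathrm{val}(\mathrm{next}(u_j))\ge v+1$, it outputs a perfect proof for $\mathrm{Enc}(v+1)$ with witness $(\mathrm{next}(u_j),v+1)$. Otherwise it outputs zeros.

**Step 2: Scaling.** Let $P$ be a sufficiently large polynomial in $n$. Scale amplifier $k$ by $2^{-kP}$. Scale the circuit for $x_k$ so that it bears that amplifier's load. Its load on earlier flags is then at most $2^{\mathrm{poly}(n)-kP}$, where the polynomial does not depend on $P$ or $R$. For large $P$, each flag bears all such loads with half its strength to spare.

Scale the controllers and their repair devices down until their load on each flag and each amplifier output is at most half of its strength. The controllers retain strength $2^{-\mathrm{poly}(n)}$, still independently of $R$.

Finally, choose $R=\mathrm{poly}(n)$ so large that the controllers and the amplifier outputs bear all loads on seeds. Every device now meets its guarantee.

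The energy has polynomial size, and its coefficients have polynomially many bits. It consists of finitely many types of threshold gates, and of devices from Lemma 4.3 with three values of $G$, one for each level of composition. So its formulas form a bounded family, and a single constant $\epsilon_0$ suffices.

**Step 3: The flags are Boolean.** Fix a stationary point at which no copy of $f$ satisfies (4). Suppose that $b_1,\dots,b_{k-1}$ are Boolean, so that $x_k$ is the intended codeword.

If fewer than $\gamma d$ outputs of amplifier $k$ are acceptable, then $b_k=0$ by Lemma 4.6(b). Otherwise at least $\gamma d$ of its seeds are acceptable, and $b_k=1$ by Lemma 4.6(a). By induction all flags are Boolean, and every amplifier with flag $1$ has at least $\gamma d$ acceptable outputs.

**Step 4: Some controller holds a solution.** If $v>0$, the last amplifier with flag $1$ has input $\mathrm{Enc}(v)$. By Lemmas 4.4 and 4.5, at least $\gamma d$ controllers obtain a Boolean $u_j$ with $\mathrm{val}(u_j)\ge v$. If $v=0$, all controllers do.

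Suppose that none of these strings solves $\mathcal J$. Then each satisfies $\mathrm{val}(\mathrm{next}(u_j))\ge v+1$. In particular $v<2^K-1$, so there is a last position $k$ with $b_k=0$. Amplifier $k$ has input $\mathrm{Enc}(v+1)$, and at least $\gamma d$ controllers supply it with perfect proofs for this input. Lemmas 4.4(a) and 4.6(a) give $b_k=1$, a contradiction.

To find a solution of $\mathcal I$ or $\mathcal J$, it therefore suffices to inspect every copy of $f$ and every controller. ∎

## 5 Discussion

Neither a potential function, nor small influence, nor constant error makes equilibria easy to find, even when all three are present. What does help is similarity of stakes. A move that gains more than $\epsilon$ raises the potential by more than $\epsilon\min_iW_i$, so there are at most $N\max_iW_i/(\epsilon\min_iW_i)$ such moves. Unless CLS is solvable in polynomial time, the stakes in any hard family must therefore differ by superpolynomial factors, as ours do.

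Our constant is very small, and we have not estimated it. A large gap remains between Corollary 3.5 and the factors achieved by algorithms such as that of [CFGS11].

Theorem 2.1 enters only through Lemma 4.2, whose role is to make a constant fraction of the groups decided. It would be interesting to know whether the PCP theorem for PPAD is necessary for Theorem 3.1. It is also open whether the theorem holds for mixed equilibria on graphs of bounded degree.
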